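\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
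\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ind}{\mathrm{ind}}

\begin{document}

\title[Jacobians in a simple isogeny class]
{On the number of Jacobians in a simple isogeny class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n$ and every sufficiently large $g$ there are
$n$ curves of genus $g$ over $\Q$, pairwise non-isomorphic over
$\overline{\Q}$, whose Jacobians are isogenous over $\Q$ and have
geometric endomorphism ring $\Z$. The curves are doubly transitive
covers of the line constructed from quadratic forms in characteristic
two.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve of genus
$g\geq 2$ over $\Q$. By Torelli's theorem, $X$ can be recovered from its
polarized Jacobian. The $L$-function of $X$ contains less information:
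by Faltings' theorems \cite{Faltings} it determines the isogeny class of
the Jacobian, and this leaves finitely many possibilities for the curve.
This paper is about the number of these possibilities when the Jacobian
is absolutely simple.

If the Jacobian is allowed to split, then large sets of curves with
isogenous Jacobians are supplied by the method of Gassmann and Sunada;
see \cite{Sunada}, \cite{KR}, \cite{PrRa}, \cite{Prasad}. For example,
the construction of Brooks, Gornet and Gustafson \cite{BGG} gives
$g^{c\log g}$ such curves over $\C$ for infinitely many $g$. Their
curves cover a common curve of positive genus, so the Jacobians are not
simple.

Simple examples are much scarcer. In genus $2$ and $3$ one can exploit
the density of Jacobians among principally polarized abelian varieties,
cf. \cite{Howe}. For $g\geq 4$, on the other hand, a very general
Jacobian is isogenous to no other Jacobian \cite{BP}. Mestre
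\cite{Mestre} found in every genus a family of \textit{pairs} of
hyperelliptic curves with isogenous and generically absolutely simple
Jacobians, and Smith \cite{Smith1}, \cite{Smith2} found further families
of pairs; see also the recent discussion in \cite{Voloch}. These works
leave open whether the number of Jacobians in an absolutely simple
isogeny class over $\Q$ is bounded. We are not aware of an earlier
construction of even three such curves in every large genus. We will
show that the number is unbounded, even when the Jacobians have no
non-trivial endomorphisms.

\begin{notn}
Throughout the paper $k$ is a number field, and curves are smooth,
projective and geometrically connected. We denote by $\cN_k(g)$ the
supremum of the integers $n$ for which there are $n$ curves of genus $g$
over $k$, pairwise non-isomorphic over $\bar{k}$, whose Jacobians are
isogenous over $k$ and satisfy $\End_{\bar{k}}=\Z$.
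\end{notn}

Our results are the following (Theorem \ref{thmMain} and Corollaries
\ref{corQ}, \ref{corNF}).
\begin{itemize}
\item $\cN_\Q(g)\to\infty$ as $g\to\infty$. More precisely, for every
$g\geq 2^{63}$
$$
\cN_\Q(g)\geq 2^{\frac{1}{8}\sqrt{\log_2 g}}.
$$
\item For fixed $n$ and large $g$, the $n$-tuples of curves that we
construct move in a family over a rational base, and the number of
moduli of this family is at least a positive constant times $g$.
\item For every $g\geq 20480$ there is a number field $k$ such that
$\cN_k(g)\geq \frac{1}{3}g^{1/6}$.
\end{itemize}

The construction starts from a symplectic space $V$ over $\F_q$ with $q$
even. For each $c\in\F_q$, the group $V\rtimes\Sp(V)$ acts doubly
transitively on the set of quadratic forms whose polar form is $c$ times
the symplectic form. These $q$ actions are inequivalent, but they have
the same character (Proposition \ref{propForms}). The group theory here
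is classical: the actions correspond to the classes in $H^1(\Sp(V),V)$
found by Pollatsek \cite{Pollatsek}, cf. \cite[$\S$7.3]{Cameron}, and
for $q=2$ the non-trivial class is the theta characteristic torsor
studied by Poonen and Rains \cite{PoRa}. Most of the paper is spent on
turning these actions into curves over $\Q$ of prescribed genus with
simple Jacobians. In $\S$\ref{SecSp} we construct an $\Sp(V)$-cover of
$\P^1_\Q$ with two special branch points. Realizing symplectic groups by
braid monodromy is an idea of Thompson and V\"olklein \cite{TV}; see
also \cite{DR}. Since we need precise local information, we give a
complete proof. In $\S$\ref{SecCurves} we lift this cover to a family of
$V\rtimes\Sp(V)$-covers, and in $\S$\ref{SecEnd} we compute the
monodromy of the resulting Jacobians by the fourth moment method of
Larsen and Katz \cite{Katz}.


\section{Preliminaries}\label{SecPrelim}

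\subsection{Covers of the line}\label{ssCovers}
Let $G$ be a finite group. By a \textit{$G$-cover of $\P^1_k$} we mean a
continuous homomorphism $\rho:\Gal(\overline{k(t)}/k(t))\to G$ whose
restriction to the Galois group of $\bar{k}(t)$ is surjective. It
defines a curve $Y$ over $k$ on which $G$ acts by $k$-automorphisms. To
a transitive $G$-set $A$ corresponds a quotient $X_A$ of $Y$, with a map
$t:X_A\to\P^1_k$ of degree $\#A$. If $B\subset\P^1(\bar{k})$ is the set
of branch points of $\rho$ and $\sigma_b$ generates an inertia group at
$b$, then the genus of $X_A$ is given by
\begin{equation}\label{eqRH}
2g(X_A)-2=-2\,\#A+\sum_{b\in B}\ind_A(\sigma_b),
\end{equation}
where $\ind_A(\sigma)$ is $\#A$ minus the number of cycles of $\sigma$
on $A$.

\begin{lem}\label{lemSunada}
If $\Q[A]\cong\Q[A']$ as $G$-modules, then $\Jac(X_A)$ and
$\Jac(X_{A'})$ are isogenous over $k$.
\end{lem}
\begin{proof}
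$\Jac(X_A)$ is $k$-isogenous to the identity component of
$\Hom_G(\Z[A],\Jac(Y))$, and the isogeny class of the latter depends
only on $\Q[A]$; cf. \cite{KR}, \cite{PrRa}.
\end{proof}

\subsection{Transvections}\label{ssTransv}
Let $q\geq 4$ be a power of $2$, and let $V\neq 0$ be a
finite-dimensional $\F_q$-vector space with a non-degenerate alternating
form $\langle\ ,\ \rangle$. The group $\Sp(V)$ is simple and acts
transitively on $V-\{0\}$. Since squaring is a bijection of $\F_q$,
every transvection in $\Sp(V)$ has the form
$$
T_v:x\mapsto x+\langle x,v\rangle v
$$
for a \textit{unique} $v\neq 0$, and $hT_vh^{-1}=T_{hv}$. The
\textit{root subgroup} of $v$ is $\{T_{\lambda v}\ |\ \lambda\in\F_q\}$.
If $\langle v,v'\rangle\neq 0$, then the root subgroups of $v$ and $v'$
generate the group $\SL_2$ of the plane spanned by $v$ and $v'$. We will
use two classification theorems.

\begin{thm}[Dickson {\cite[II.8.27]{Huppert}}]\label{thmDickson}
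A subgroup of $\SL_2(\F_q)$ either lies in a Borel subgroup, or lies in
a dihedral subgroup of order $2(q\pm 1)$, or is isomorphic to
$\SL_2(\F_{q'})$ for a subfield $\F_{q'}\subset\F_q$.
\end{thm}

\begin{thm}[McLaughlin \cite{McL}]\label{thmMcL}
A subgroup of $\Sp(V)$ which is generated by root subgroups and acts
irreducibly on $V$ is equal to $\Sp(V)$.
\end{thm}

\subsection{Twisted homology}\label{ssTwisted}
Let $\Lambda=\F_{q^2}$, with conjugation $\bar{x}=x^q$. Let
$D\subset\P^1(\C)$ be a finite set with $\#D\geq 4$, and let $\cL$ be a
rank-one local system of $\Lambda$-vector spaces on $\P^1(\C)-D$. Assume
that its monodromy $\tau_P$ around each $P\in D$ satisfies
$\tau_P\bar{\tau}_P=1$ and $\tau_P\neq 1$. A circle along which $\cL$
has non-trivial monodromy has no homology with coefficients in $\cL$.
Therefore $W=H^1(\P^1(\C)-D,\cL)$ is identified with both the ordinary
and the locally finite first homology. It has dimension $\#D-2$, and it
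carries a perfect sesquilinear intersection pairing $(\ ,\ )$. We recall
some standard facts; see \cite[$\S\S$2, 9]{DM}, where the coefficient
field is $\C$ but the arguments use only that the elements $\tau_P-1$
are invertible.
\begin{enumerate}
\item[(H1)] Cutting the surface along disjoint circles with non-trivial
monodromy decomposes $W$ into the orthogonal direct sum of the first
homology groups of the pieces.
\item[(H2)] A simple arc $\gamma$ joining two points of $D$ defines a
class $[\gamma]\in W$ up to a scalar. Two disjoint arcs have orthogonal
classes. Two arcs with exactly one common point, which is either a
common endpoint or a transversal crossing, have non-orthogonal classes.
If $D$ lies on a circle, then the arcs between consecutive points span
$W$.
\item[(H3)] Let $\gamma$ join $P$ and $P'$. Consider the Dehn twist
along the boundary of a thin disc around $\gamma$, lifted to $\cL$ by
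the identity outside the disc. It acts on $W$ by
$$
w\mapsto w+\kappa\,(w,[\gamma])\,[\gamma],\qquad \kappa\neq 0,
$$
and it multiplies $[\gamma]$ by $(\tau_P\tau_{P'})^{\pm 1}$. The sign
depends only on the direction of the twist.
\end{enumerate}


\section{Quadratic forms}\label{SecForms}

Let $V$ be as in $\S$\ref{ssTransv}. Put
$$
d=\#V,\qquad H=\Sp(V),\qquad G=V\rtimes H.
$$
For $c\in\F_q$, let $A_c$ be the set of quadratic forms $Q:V\to\F_q$
such that
$$
Q(x+y)+Q(x)+Q(y)=c\langle x,y\rangle\quad\text{for all }x,y\in V.
$$
Each $A_c$ is non-empty, and $A_0$ consists of the forms
$\langle v,\cdot\rangle^2$, $v\in V$. The group $G$ acts on $A_c$ by
$$
\big((v,h)Q\big)(x)=Q(h^{-1}x)+\langle v,x\rangle^2.
$$
Thus $A_0$ is $V$ with the usual affine action.

\begin{prop}\label{propForms}\hfill
\begin{enumerate}
\item[(i)] $A_c$ has $d$ elements, and $G$ acts on it doubly
transitively.
\item[(ii)] $\Q[A_c]\cong\Q[A_0]$ as $G$-modules.
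\item[(iii)] If $c\neq c'$, then $A_c$ and $A_{c'}$ are not isomorphic
as $G$-sets.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The subgroup $V$ acts simply transitively on $A_c$. Hence the
stabilizer of $Q\in A_c$ maps isomorphically onto $H$. If we identify
$A_c$ with $V$ by taking $Q$ as the origin, this stabilizer acts through
the linear action of $H$, which is transitive on $V-\{0\}$.

(ii) Let $\Tr:\F_q\to\F_2$ be the trace. For $x\in V$ define a function
on $A_c$ by $e_x(Q)=(-1)^{\Tr\, Q(x)}$. Since $\Tr(y^2)=\Tr(y)$, we have
\begin{equation}\label{eqMonomial}
e_x\big((v,h)Q\big)=(-1)^{\Tr\langle v,x\rangle}\,e_{h^{-1}x}(Q).
\end{equation}
In particular, the $d$ functions $e_x$ are eigenvectors of $V$ with
distinct characters, so they form a basis of the space of $\Q$-valued
functions on $A_c$. By (\ref{eqMonomial}), the matrices of the elements
of $G$ in this basis do not depend on $c$.

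(iii) A bijection $A_c\to A_{c'}$ which commutes with $V$ has the form
$Q\mapsto Q+Q_0$ with $Q_0\in A_{c+c'}$. If it also commutes with $H$,
then $Q_0$ is $H$-invariant, hence constant on $V-\{0\}$. Since
$Q_0(\lambda x)=\lambda^2Q_0(x)$ and $q>2$, this forces $Q_0=0$, so
$c=c'$.
\end{proof}


\section{Symplectic covers of the line}\label{SecSp}

\begin{defn}\label{defAdm}
An $H$-cover of $\P^1_k$ is \textit{admissible} if it has
\begin{enumerate}
\item[(a)] a $k$-rational branch point whose inertia group is generated
by an element of order $3$ fixing no non-zero vector of $V$;
\item[(b)] a $k$-rational branch point whose inertia group is generated
by a transvection.
\end{enumerate}
\end{defn}

In this section we construct admissible covers over $\Q$. Let $a\geq 3$
be a power of $3$, and put
$$
N=3a,\qquad q=2^a.
$$
Since $2$ is a primitive root modulo $N$, its order is $2a$ and
$q\equiv -1\pmod N$. Fix $\theta\in\Lambda^\times$ of order $N$. Then
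$\bar{\theta}=\theta^{-1}$.

\subsection{A local system over $\Q$}\label{ssLS}
Let $M$ be the set of elements of order $3$ or $N$ in the cyclic group
$\Hom(\mu_N(\overline{\Q}),\Z/N\Z)$. It has $2a+2$ elements, and
$\Gal(\overline{\Q}/\Q)$ acts on it through the inverse of the
cyclotomic character. Let $\A$ be the variety over $\Q$ whose geometric
points are the functions
$$
P:M\to\overline{\Q},\qquad P(-r)=-P(r),
$$
with Galois action $(\sigma P)(r)=\sigma(P(\sigma^{-1}r))$. By Hilbert's
Theorem 90, $\A$ is an affine space of dimension $a+1$ over $\Q$. Let
$S\subset\A$ be the open subset where $P$ is injective. Geometrically,
$S$ is the complement of $(a+1)^2$ hyperplanes.

Let $y$ be a coordinate on $\P^1$. There is a $\Z/N\Z$-cover of $\P^1_S$
with a marked section above $y=0$ which is branched exactly along the
points $y=P(r)$, and whose tame inertia character at $P(r)$ is $r$.
Indeed, after identifying $\mu_N$ with $\Z/N\Z$, such a cover is given
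over $\overline{\Q}$ by
$$
z^N=\prod_{r\in M}\big(1-y/P(r)\big)^{r},
$$
with the section $z=1$. It is unramified at $y=\infty$ because
$\sum r=0$. A marked cover with these inertia characters is unique up to
a unique isomorphism, so it descends to $\Q$. Let $\cL$ be the rank-one
$\Lambda$-local system obtained from it through the character
$1\mapsto\theta$. Over $\C$, the monodromy $\tau_r$ of $\cL$ around
$P(r)$ has the same order as $r$, and $\tau_r\tau_{r'}=1$ only when
$r'=-r$.

The pullback of the cover by $\iota:y\mapsto -y$ has the opposite
inertia characters. By uniqueness, $\iota$ lifts to a conjugate-linear
involution of $\cL$, defined over $\Q$. The groups
$H^1(\P^1-P(M),\cL)$ form a local system $\cW$ of rank $2a$ on $S$, on
which $\iota$ acts conjugate-linearly. Its fixed part $\cV$ is a local
system of $\F_q$-vector spaces of rank $2a$ on $S$, and
$\cW=\cV\otimes\Lambda$. Let $V\subset W$ be the stalks at a point of
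$S(\C)$.

\begin{lem}
The intersection pairing restricts to a non-degenerate alternating
$\F_q$-bilinear form on $V$, and $\pi_1(S)$ acts on $V$ through
$\Sp(V)$.
\end{lem}
\begin{proof}
As $\iota$ preserves the orientation,
$(\iota w,\iota w')=\overline{(w,w')}$. Hence the pairing is
$\F_q$-valued on $V$, and it is non-degenerate there because
$W=V\otimes\Lambda$. Repeat the construction with $\Lambda$ replaced by
its ring of Witt vectors and $\theta$ by its Teichm\"uller lift. Since
the $\tau_r-1$ are units, we obtain a free module lifting $W$, with a
skew-Hermitian pairing. On the fixed part of $\iota$ this pairing is
skew-symmetric with values in a ring of characteristic zero, so it is
alternating, and so is its reduction. Finally, the form is invariant
under the arithmetic fundamental group because Tate twists are trivial
modulo $2$.
\end{proof}

\subsection{Monodromy}

\begin{thm}\label{thmSp}
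The image $\Gamma$ of $\pi_1(S(\C))$ in $\Sp(V)$ is the whole group.
\end{thm}
\begin{proof}
Fix $r_0\in M$ of order $3$. Choose one element from each of the $a$
pairs $\pm r$ of order $N$ in such a way that the sum of the chosen
elements has order $N$. This is possible, since reversing one choice
changes the sum by a generator. We take a base point for which all the
$P(r)$ lie on the unit circle, $P(r_0)=1$, and the points corresponding
to the chosen elements lie in a small disc $\Delta$ around $i$. The
monodromy $\tau_\Delta$ of $\cL$ along $\partial\Delta$ has order $N$.

A loop in $S(\C)$ gives a homeomorphism of the sphere fixing $0$ and the
points $P(r)$. It acts on $W$ through the lift to $\cL$ which is the
identity above $0$. We use two kinds of loops.

First, let $\delta_r$ be the diameter joining $P(r)$ and $-P(r)$. Move
these two points along $\delta_r$ close to $0$, turn them once around
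$0$, and move them back. This gives the Dehn twist around $\delta_r$.
Since $\tau_r\tau_{-r}=1$, its lift is the one in (H3), and it acts as a
transvection. Thus $T_{v_r}\in\Gamma$ for a vector $v_r\in V$
proportional to $[\delta_r]$. By (H2), the vectors attached to distinct
diameters are non-orthogonal.

Second, let $\varepsilon$ be the arc of the unit circle between two
consecutive points, and let $\varepsilon'=\iota(\varepsilon)$. The
product $b_\varepsilon$ of the Dehn twists around $\varepsilon$ and
$\varepsilon'$ comes from a loop in $S(\C)$. By (H3), it multiplies
$[\varepsilon]$ and $[\varepsilon']$ by mutually inverse scalars. These
scalars have odd order, and they are not $1$ because consecutive points
are not antipodal. Hence they are distinct.

\textit{Step 1. The root subgroup of $v_{r_0}$ lies in $\Gamma$.}
Let $\Pi\subset W$ be the homology of the sphere with $\pm1$ and
$\pm\Delta$ removed. By (H1), $\Pi$ is a non-degenerate plane. It
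contains $v_{r_0}$ and is stable under $\iota$, so
$\Pi=\Pi_0\otimes\Lambda$ with $\Pi_0=\Pi\cap V$. Let $x=P(r_0)$ move in
$\C-(\{0\}\cup\Delta\cup-\Delta)$, keeping the points in $\pm\Delta$
fixed. These loops preserve $\Pi_0$. Denote their image in
$\Sp(\Pi_0)=\SL_2(\F_q)$ by $\Gamma_0$. Since $q$ is even, we can regard
$\Gamma_0$ as a subgroup of $\PGL(\Pi)$.

The pure mapping class group of the four-punctured sphere, which is
$\pi_1(\P^1-\{0,1,\infty\})$, also acts projectively on $\Pi$. Let
$\Gamma_1\subset\PGL(\Pi)$ be its image. This mapping class group is
generated by two Dehn twists, along curves enclosing $\{1,\Delta\}$ and
$\{1,-\Delta\}$. As $\tau_{r_0}\tau_\Delta$ and
$\tau_{r_0}\tau_\Delta^{-1}$ have order $N$, (H3) shows that $\Gamma_1$
is generated by two elements of order $N$. In particular, $\Gamma_1$ has
no subgroup of index $2$. On the other hand, the cross-ratio of
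$(x,-x,i,-i)$ is $\big(\frac{x-i}{x+i}\big)^2$, and this function
defines an unramified double cover
$$
\P^1-\{0,\infty,\pm i\}\longrightarrow\P^1-\{0,1,\infty\}.
$$
Therefore $\Gamma_0$ has index at most $2$ in $\Gamma_1$, and so
$\Gamma_0=\Gamma_1$.

We now apply Theorem \ref{thmDickson} to $\Gamma_0$. It does not lie in
a Borel subgroup, since $N\nmid q(q-1)$. It does not lie in a dihedral
group of order $2(q\pm1)$, since it is generated by elements of odd
order and contains the involution $T_{v_{r_0}}$. Hence
$\Gamma_0\cong\SL_2(\F_{q'})$ with $N\mid q'^2-1$, which forces $q'=q$.
It follows that $\Gamma$ moves $v_{r_0}$ to each of its non-zero
multiples, and the claim follows by conjugating $T_{v_{r_0}}$.

\textit{Step 2. Conclusion.} Call $v\in V-\{0\}$ \textit{full} if its
root subgroup lies in $\Gamma$. The set of full vectors is stable under
$\Gamma$. Suppose $v$ is full, $T_{v'}\in\Gamma$ and
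$\langle v,v'\rangle\neq 0$. Then $v$ and $T_{v'}v$ are non-orthogonal
full vectors, so $\Gamma$ contains the group $\SL_2$ of the plane which
they span, and $v'$ is full. Thus all the $v_r$ are full.

Join two full vectors by an edge if they are non-orthogonal. Let $\cC$
be the connected component of this graph containing the $v_r$, and let
$V'$ be its span. Consider an arc $\varepsilon$ as above. There are
$a+1\geq 3$ diameters, so one of them is disjoint from $\varepsilon$ and
$\varepsilon'$, and $b_\varepsilon$ fixes the corresponding vector.
Hence $b_\varepsilon$ preserves $\cC$ and $V'$. If $P(r)$ is an endpoint
of $\varepsilon$, then by (H2) and (H3)
$$
(b_\varepsilon-1)v_r=\kappa[\varepsilon]+\kappa'[\varepsilon'],
\qquad \kappa\kappa'\neq 0.
$$
The two summands are eigenvectors of $b_\varepsilon$ with distinct
eigenvalues, so $[\varepsilon]\in V'\otimes\Lambda$. These classes span
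$W$, so $V'=V$.

Finally, consider a non-zero subspace of $V$ which is stable under the
root subgroups of the vectors in $\cC$. It is not orthogonal to all of
$\cC$, so it contains a vector of $\cC$. By connectedness it contains
all of $\cC$, hence is equal to $V$. Theorem \ref{thmMcL} now gives
$\Gamma=\Sp(V)$.
\end{proof}

\subsection{Restriction to a line}

\begin{thm}\label{thmAdm}
There is an admissible $\Sp_{2a}(\F_{2^a})$-cover of $\P^1_\Q$ with at
most $(a+1)^2+1$ branch points.
\end{thm}
\begin{proof}
Fix $r_1\in M$ of order $N$. Every element of $M$ is $jr_1$ or $jar_1$
with $j$ prime to $3$. Define
$$
P^0(jr_1)=P^0(jar_1)=\Big(\frac{j}{3}\Big)\sqrt{-3}.
$$
This function is odd and Galois equivariant, so $P^0\in\A(\Q)$. We will
restrict $\cV$ to the line $t\mapsto P^0+tw$ for a general $w\in\A(\Q)$.
The restriction is unramified away from $t=\infty$ and the points where
the line meets the $(a+1)^2$ hyperplanes.

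As $t$ turns around $0$, the points $P(r)$ form two clusters, near
$\sqrt{-3}$ and $-\sqrt{-3}$, and each cluster makes one full turn. The
sum of the labels in the first cluster is
$$
ar_1+\sum_{m=0}^{a-1}(1+3m)r_1=2ar_1,
$$
since $a$ is odd. This element has order $3$. By (H1), $W$ is the direct
sum of the homology groups of two punctured discs around the clusters,
because the remaining annulus has no homology. The loop is the product
of the Dehn twists along the boundaries of the discs, so it acts on the
two summands as multiplication by the two primitive cube roots of unity.
This gives (a) of Definition \ref{defAdm}.

The hyperplane $P(ar_1)=0$ is defined over $\Q$ and does not contain
$P^0$. For general $w$, the line crosses it transversally at a rational
point which lies on no other hyperplane. The local monodromy there is a
transvection, as we saw in the proof of Theorem \ref{thmSp}. This gives
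(b).

It remains to check that the geometric monodromy on the line is
$\Sp(V)$. The map $\mathbb{G}_m\times\A\to\A$, $(t,w)\mapsto P^0+tw$,
becomes a projection after a change of coordinates. By Theorem
\ref{thmSp}, the pullback of $\cV$ therefore has Galois group $\Sp(V)$
over $\overline{\Q}(w,t)$. Its Galois group over $\overline{\Q(w)}(t)$
is a normal subgroup, which is non-trivial because of the ramification
at $t=0$. Since $\Sp(V)$ is simple, this subgroup is $\Sp(V)$. By the
Bertini--Noether theorem, the same holds for all $w$ in a dense open
subset of $\A$, and this subset has rational points.
\end{proof}


\section{The curves $X_{u,c}$}\label{SecCurves}

We return to the notation of $\S$\ref{SecForms}, so $q\geq 4$ is any
power of $2$. In this section and the next one we assume that there is
an admissible $H$-cover of $\P^1_k$ with $\beta$ branch points, and we
fix an integer
$$
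g\geq\beta d^3.
$$
Note that $\beta\geq 3$, since $H$ is not cyclic, and that $d\geq 16$.

\subsection{Adjusting the genus}

\begin{lem}\label{lemAdjust}
There is an $H$-cover $\rho$ of $\P^1_k$ with the following properties.
The curve $Z$ corresponding to the $H$-set $V-\{0\}$ has a $k$-rational
point $z_0$ lying over a branch point of $\rho$, and its genus $g_Z$
satisfies
\begin{equation}\label{eqGenus}
g=g_Z-1+ed/2
\end{equation}
for an integer $e\geq\max(g_Z+2d,\ g/d)$.
\end{lem}
\begin{proof}
Choose the coordinate so that the branch points (a) and (b) of the
admissible cover are $0$ and $\infty$, respectively. Let
$R\leq\beta d$ be the sum of $\ind_V(\sigma_b)$ over its branch points.
The point $0$ contributes $2(d-1)/3$ to this sum.

Put $\nu=3d/2$. For $0\leq j<d/2$, choose $\varphi\in k(t)$ of degree
$\nu$ which has $j$ triple zeros, $\nu-3j$ simple zeros, and $\nu$
simple poles, one of them at $\infty$. After multiplying $\varphi$ by a
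suitable constant, it is unramified over all the branch points other
than $0$. Let $\rho$ be the pullback of the admissible cover by
$\varphi$. Over $\bar{k}$, a common subcover of $\varphi$ and of the
admissible cover is branched only over $0$, so it is trivial. Hence
$\rho$ is an $H$-cover.

The inertia group of $\rho$ at $\infty$ is $\{1,T_v\}$ for some $v$. The
decomposition group normalizes it, hence fixes $v$. This gives the
rational point $z_0$.

The cover $\rho$ is unramified at the triple zeros of $\varphi$, so
(\ref{eqRH}) gives
$$
g_Z=2-d+\frac{\nu R}{2}-j(d-1)\leq\frac{3}{4}\beta d^2.
$$
As $j$ varies, $g_Z$ runs through all the residues modulo $d/2$. We
choose $j$ so that $e=2(g-g_Z+1)/d$ is an integer. Since $g_Z\leq g/2$,
we have $e\geq g/d\geq\beta d^2\geq g_Z+2d$.
\end{proof}

\subsection{Construction}\label{ssConstr}
Let $B$ be the set of branch points of $\rho$, let $T=\P^1-B$, and let
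$\pi:Z\to\P^1$ be the projection. The stabilizer $\Aut(B)$ of $B$ in
$\PGL_2(\bar{k})$ is finite. Let
$$
L=H^0(Z,\mathcal{O}(2ez_0)),
$$
considered as an affine space of dimension $2e+1-g_Z$ over $k$. Since
$2e\geq 2g_Z+4d$, the Riemann--Roch theorem has the following
consequence:
\begin{itemize}
\item[($*$)] The restriction of $u\in L$ to a subscheme of $Z-\{z_0\}$
of length at most $4d$, and its polar coefficient of order $2e$ at
$z_0$, can be prescribed arbitrarily.
\end{itemize}

\begin{lem}\label{lemU}
There is a dense open subset $U\subset L$ such that every
$u\in U(\bar{k})$ has $2e$ simple zeros, which map bijectively onto a
set $B_u\subset T$, and no non-trivial element of $\Aut(B)$ preserves
$B_u$.
\end{lem}
\begin{proof}
The functions which have a pole of order less than $2e$, or a zero over
$B$, lie in finitely many hyperplanes. By ($*$), those with a double
zero or with two zeros in one fiber of $\pi$ lie in one-parameter
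families of subspaces of codimension $2$. Finally, let
$1\neq\gamma\in\Aut(B)$. Among the functions with a pole of order $2e$,
the invariance under $\gamma$ of the push-forward of the divisor of
zeros is a closed condition. It is a proper condition: if $t_0\in T$ and
$\gamma t_0\neq t_0$, then by ($*$) there is such a function which
vanishes at a point over $t_0$ and at no point over $\gamma t_0$.
\end{proof}

From now on $\cV$ denotes the local system on $T$ defined by $\rho$. The
fiber of $\pi$ over a geometric point of $T$ is the set of non-zero
vectors in the stalk of $\cV$. Hence there is a surjective homomorphism
of sheaves on $T$
$$
\alpha:\pi_*(\Z/2\Z)\to\cV,\qquad f\mapsto\sum_{v\neq 0}f(v)v.
$$
For $u\in U(k)$, the square roots of $u$ form a torsor under
$\pi_*(\Z/2\Z)$ over $T-B_u$. Let $X_u^\circ$ be the $\cV$-torsor
obtained from it by pushing out along $\alpha$. A cocycle $\xi_u$
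representing $X_u^\circ$ gives a homomorphism
$$
\rho_u=(\xi_u,\rho):\Gal(\overline{k(t)}/k(t))\to G,
$$
which is well-defined up to conjugation by $V$. We use the same notation
for $u\in U(\bar{k})$, replacing $k$ by a finite extension.

\begin{lem}\label{lemInertia}
The homomorphism $\rho_u$ is a $G$-cover with branch locus $B\cup B_u$.
At a point of $B$ its inertia group is conjugate to the inertia group of
$\rho$ in $H\subset G$. At a point of $B_u$ its inertia group is
generated by a non-zero element of $V$.
\end{lem}
\begin{proof}
At every point of $Z$ over $B$ the function $u$ has even valuation, so
it is a square in the completion of $\bar{k}(Z)$. Hence $\xi_u$ is a
coboundary on the inertia groups at $B$. Over a point of $B_u$ the cover
$\rho$ is unramified and $u$ has odd valuation at exactly one point of
the fiber. The inertia group is then generated by the vector
corresponding to that point. Thus the geometric image of $\rho_u$
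surjects onto $H$ and contains a non-zero element of $V$. It follows
that it contains $V$, and is equal to $G$.
\end{proof}

\begin{defn}
For $c\in\F_q$, let $X_{u,c}$ be the curve corresponding to the
$G$-cover $\rho_u$ and the $G$-set $A_c$. In particular, $X_{u,0}$ is
the smooth completion of $X_u^\circ$.
\end{defn}

\begin{prop}\label{propIsog}
For $u\in U(k)$, the $q$ curves $X_{u,c}$ have genus $g$, and their
Jacobians are isogenous over $k$.
\end{prop}
\begin{proof}
The isogenies are given by Proposition \ref{propForms}(ii) and Lemma
\ref{lemSunada}. We compare (\ref{eqRH}) for $X_{u,0}$ and for $Z$,
which have degrees $d$ and $d-1$. By Lemma \ref{lemInertia}, the points
of $B$ contribute equally to the two formulas, and each of the $2e$
points of $B_u$ contributes $d/2$ to the first. Hence
$2g(X_{u,0})-2=2g_Z-4+ed$, and $g(X_{u,0})=g$ by (\ref{eqGenus}).
\end{proof}

\subsection{Isomorphisms}

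\begin{prop}\label{propDistinct}
Let $u,u'\in U(\bar{k})$, and suppose $X_{u,c}\cong X_{u',c'}$ over
$\bar{k}$. Then $B_{u'}=\gamma B_u$ for some $\gamma\in\Aut(B)$. If
$u=u'$, then $c=c'$.
\end{prop}
\begin{proof}
Identify the two curves, and let $t,t'$ be their two maps of degree $d$
to $\P^1$. If $t$ and $t'$ generated the function field, then Riemann's
inequality \cite[Cor. 3.11.4]{Stichtenoth} would give $g\leq(d-1)^2$,
which is false. Since a doubly transitive action is primitive, there is
no field strictly between $\bar{k}(t)$ and the function field. Therefore
$t'\in\bar{k}(t)$, and by comparing degrees $t'=\gamma\circ t$ for some
$\gamma\in\PGL_2(\bar{k})$.

The map $\gamma$ matches the branch points of the two covers, together
with their ramification types. The number of fixed points of an element
of $G$ on $A_c$ does not depend on $c$. Hence, by Lemma
\ref{lemInertia}, the inertia group at a point of $B$ acts non-trivially
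and has a fixed point, whereas the inertia group at a point of $B_u$ has
no fixed points. Thus $\gamma B=B$ and $\gamma B_u=B_{u'}$.

If $u=u'$, then $\gamma=1$ by Lemma \ref{lemU}. The two curves are then
isomorphic as covers of $\P^1_{\bar{k}}$, so $A_c\cong A_{c'}$ as
$G$-sets. By Proposition \ref{propForms}(iii), $c=c'$.
\end{proof}

After shrinking $U$, we may assume that the curves $X_{u,0}$ are the
fibers of a smooth projective family $\mathcal{X}\to U$, which contains
the family of torsors $X_u^\circ$ as a fiberwise dense open subscheme.

\begin{cor}\label{corModuli}
The image of $U$ in the moduli space of curves of genus $g$ has
dimension at least $g/d$.
\end{cor}
\begin{proof}
By Proposition \ref{propDistinct}, the isomorphism class of $X_{u,0}$
leaves finitely many possibilities for $B_u$, hence for the divisor of
$u$. So the fibers of the map to the moduli space have dimension at most
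$1$, and its image has dimension at least $2e-g_Z\geq e\geq g/d$.
\end{proof}


\section{Endomorphisms of the Jacobians}\label{SecEnd}

Fix a prime $\ell$. The groups $H^1(X_{u,0}\otimes\bar{k},\Q_\ell)$ form
a local system on $U$. Let $E$ be a stalk of this local system; it is a
symplectic space of dimension $2g$.

The objects $Z$, $z_0$, $T$, $\cV$, $L$, $U$ and $\mathcal{X}$ extend
over a ring $\mathcal{O}=\mathcal{O}_k[1/m]$ with $2\ell\mid m$. We take
$m$ so divisible that the following hold: $Z$ and $\mathcal{X}\to U$
remain smooth and projective with geometrically connected fibers; $\pi$
is \'etale over $T$; $U$ meets every fiber of $L$; and the family of
torsors remains fiberwise dense in $\mathcal{X}$. Fix a residue field
$F_0$ of $\mathcal{O}$. In what follows, $F$ runs through the finite
extensions of $F_0$, and the implied constants do not depend on $F$. For
$u\in U(F)$, the trace of Frobenius on $E$ is
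$$
a(u)=\#F+1-\#X_{u,0}(F).
$$

\begin{lem}\label{lemMoment}
As $\#F\to\infty$,
$$
\frac{1}{\#U(F)}\sum_{u\in U(F)}a(u)^4\leq(3+o(1))(\#F)^2.
$$
\end{lem}
\begin{proof}
Choose $u$ uniformly at random in the whole vector space $L(F)$, and
write $\E$ for the expectation. For $t\in T(F)$ let $Z_t$ be the fiber
of $\pi$. We define a random variable $Y_t$ as follows. If $u$ is not
invertible on $Z_t$, then $Y_t=0$. Otherwise, the construction of
$\S$\ref{ssConstr} gives a $\cV_t$-torsor over $F$, and $Y_t+1$ is its
number of rational points. Since $Y_t$ depends only on $u|_{Z_t}$,
property ($*$) implies that any four of the variables $Y_t$ are
independent.

Put $f=\#\cV_t(F)=1+\#Z_t(F)$. As $F$ is finite, $H^1(F,\cV_t)$ also has
order $f$. Moreover, $F$ has cohomological dimension $1$, so the
homomorphism
$$
\mathcal{O}(Z_t)^\times\twoheadrightarrow H^1(Z_t,\Z/2\Z)
\xrightarrow{\ \alpha\ }H^1(F,\cV_t)
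$$
is surjective. Thus, given that $u$ is invertible on $Z_t$, the class of
the torsor is uniformly distributed. Hence $Y_t$ takes the value $f-1$
with conditional probability $1/f$, and the value $-1$ otherwise. It
follows that
$$
\E(Y_t)=0,\qquad \E(Y_t^2)\leq f-1=\#Z_t(F),\qquad |Y_t|\leq d.
$$
Expanding the fourth power and using independence, we get
\begin{align*}
\E\Big(\big(\sum_tY_t\big)^4\Big)
&=\sum_t\E(Y_t^4)+3\sum_{t\neq t'}\E(Y_t^2)\E(Y_{t'}^2)\\
&\leq O(\#F)+3(\#Z(F))^2=(3+o(1))(\#F)^2.
\end{align*}
The last equality holds because $Z$ is geometrically connected.

For $u\in U(F)$ we have $a(u)=-\sum_tY_t+O(1)$. Since fourth powers are
non-negative and $\#U(F)/\#L(F)\to 1$, the lemma follows from
Minkowski's inequality.
\end{proof}

\begin{thm}\label{thmBig}
The image of $\pi_1(U_{\bar{k}})$ is Zariski dense in $\Sp(E)$.
\end{thm}
\begin{proof}
The first part of the argument is Larsen's alternative \cite{Katz}. Let
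$\Gamma'\subset\Sp(E)$ be the image of $\pi_1(U_{\bar{F}_0})$, and let
$\mu$ be the dimension of the space of $\Gamma'$-coinvariants of
$E^{\otimes 4}$. The local system $E$ is pure of weight $1$. By the
Lefschetz trace formula and Deligne's bound on weights
\cite[3.3.1]{WeilII}, the average in Lemma \ref{lemMoment}, divided by
$(\#F)^2$, is equal to
$$
\sum_{j=1}^{\mu}\eta_j^{[F:F_0]}+o(1),
$$
where the $\eta_j$ are complex numbers of absolute value $1$ coming from
the top cohomology with compact support. The upper limit of this
expression is $\mu$, so $\mu\leq 3$.

The representation $E$ of $\Gamma'$ is semisimple
\cite[3.4.1(iii)]{WeilII} and self-dual, so
$\dim\End_{\Gamma'}(E\otimes E)=\mu\leq 3$. Now $E\otimes E$ is the
direct sum of three non-zero subrepresentations: $\Sym^2E$, a trivial
line, and the complement of this line in $\wedge^2E$. Each of them must
therefore be irreducible. In particular, $\Gamma'$ acts irreducibly on
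$\Sym^2E\cong\mathfrak{sp}(E)$.

Let $\mathfrak{g}\subset\mathfrak{sp}(E)$ be the Lie algebra of the
Zariski closure of the image of $\pi_1(U_{\bar{k}})$. It is stable under
$\pi_1(U_k)$. Since $U_{\mathcal{O}}$ is normal, $\pi_1(U_k)$ surjects
onto $\pi_1(U_{\mathcal{O}})$, so $\mathfrak{g}$ is stable under
$\Gamma'$. Hence $\mathfrak{g}=0$ or $\mathfrak{g}=\mathfrak{sp}(E)$.

Suppose $\mathfrak{g}=0$. Then the monodromy becomes trivial on a
connected finite \'etale cover of $U_\C$. By the theorem of the fixed
part \cite[$\S$4.1]{HodgeII}, the polarized Hodge structure on
$H^1(X_{u,0},\Z)$ is then constant. By Torelli's theorem all the curves
$X_{u,0}$ are isomorphic, which contradicts Corollary \ref{corModuli}.
\end{proof}

\begin{cor}\label{corEnd}
For all $u\in U(k)$ outside a thin set,
$\End_{\bar{k}}(\Jac(X_{u,0}))=\Z$.
\end{cor}
\begin{proof}
We use Serre's form of Hilbert's irreducibility theorem for $\ell$-adic
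representations \cite[$\S$10.6]{Serre}: for $u\in U(k)$ outside a thin
set, the image of $\Gal(\bar{k}/k)$ acting on the stalk at $u$ is the
whole image of $\pi_1(U_k)$. For such $u$, Theorem \ref{thmBig} shows
that the Zariski closure of every open subgroup of this image contains
$\Sp(E)$. An endomorphism of the Jacobian is defined over a finite
extension of $k$, so it commutes with $\Sp(E)$ and acts on $E$ as a
scalar. This scalar is rational, since the trace of an endomorphism is
an integer. Hence the endomorphism lies in $\Z$.
\end{proof}


\section{Isogenous Jacobians}\label{SecMain}

\begin{thm}\label{thmMain}
Let $q\geq 4$ be a power of $2$, and let $V$ be a symplectic space over
$\F_q$ with $d$ elements. Assume that there is an admissible
$\Sp(V)$-cover of $\P^1_k$ with $\beta$ branch points. Then
$$
\cN_k(g)\geq q\quad\text{for every } g\geq\beta d^3.
$$
More precisely, let $U$ and $X_{u,c}$ be as in $\S$\ref{SecCurves}, so
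that the curves $X_{u,0}$ have at least $g/d$ moduli. For a Zariski
dense set of $u\in U(k)$, the $q$ curves $X_{u,c}$ have genus $g$ and
are pairwise non-isomorphic over $\bar{k}$, and their Jacobians are
isogenous over $k$ and have geometric endomorphism ring $\Z$.
\end{thm}
\begin{proof}
Since $U$ is open in an affine space, the complement of a thin subset of
$U(k)$ is Zariski dense. The condition $\End_{\bar{k}}=\Z$ is invariant
under isogeny. The theorem now follows from Propositions \ref{propIsog}
and \ref{propDistinct} and Corollaries \ref{corModuli} and \ref{corEnd}.
\end{proof}

\begin{cor}\label{corQ}
If $a\geq 3$ is a power of $3$ and $g\geq 2^{7a^2}$, then
$\cN_\Q(g)\geq 2^a$. In particular,
$$
\cN_\Q(g)\geq 2^{\frac{1}{8}\sqrt{\log_2 g}}\quad\text{for every }
g\geq 2^{63}.
$$
\end{cor}
\begin{proof}
For the cover of Theorem \ref{thmAdm} we have $q=2^a$, $d=2^{2a^2}$ and
$\beta\leq(a+1)^2+1\leq 2^{a^2}$. This gives the first claim. For the
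second, let $a$ be the largest power of $3$ with $7a^2\leq\log_2g$. Then
$a\geq 3$ and $63a^2>\log_2g$.
\end{proof}

\begin{cor}\label{corNF}
For every $g\geq 20480$ there is a number field $k$ such that
$\cN_k(g)\geq\frac{1}{3}g^{1/6}$.
\end{cor}
\begin{proof}
Let $q$ be the largest power of $2$ with $5q^6\leq g$. Then $q\geq 4$
and $q>\frac{1}{3}g^{1/6}$. Take $V=\F_q^2$. An element of order $3$ in
$\SL_2(\F_q)$ fixes no non-zero vector. Consider the tuple consisting of
such an element, a transvection, two generators of $\SL_2(\F_q)$, and
the inverse of the product of these four. By the Riemann existence
theorem, it gives an $\SL_2(\F_q)$-cover of $\P^1_{\overline{\Q}}$ with
at most $5$ branch points. This cover is defined and admissible over a
sufficiently large number field, and Theorem \ref{thmMain} applies with
$\beta d^3\leq 5q^6$.
\end{proof}

\begin{rem}
An abelian variety with endomorphism ring $\Z$ has at most one principal
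polarization. Hence, by Torelli's theorem, the $q$ Jacobians in Theorem
\ref{thmMain} are pairwise non-isomorphic over $\bar{k}$ even as
unpolarized abelian varieties.
\end{rem}

\begin{rem}
Take $k=\Q$, and specialize $t$ in the cover $\rho_u$ by Hilbert's
irreducibility theorem. By Proposition \ref{propForms}, one obtains
$2^a$ pairwise non-isomorphic number fields of degree $2^{2a^2}$ which
have the same Dedekind zeta function and have no proper subfields other
than $\Q$.
\end{rem}

\begin{rem}
Our results are lower bounds only. Whether $\cN_\Q(g)$ is finite for a
fixed $g\geq 2$ is a question of uniform boundedness of isogenies, on
which the present method gives no information.
\end{rem}


\end{document}
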